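\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{algorithm}{Algorithm}[section]
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ep}{\mathrm{E}}
\renewcommand{\Pr}{\mathrm{P}}

\title[Nonparametric Sample Selection]{Nonparametric Sample Selection with Three or Four Instrument Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We remove the parametric ingredients from the Heckman selection model while keeping the instrument discrete. An outcome $Y^*$ is observed when an independent shock falls below $\nu(Z)+g(Y^*)$. The outcome distribution, the sorting function $g$ and the log-concave distribution function of the shock are all unknown, so the copula ranges over an infinite-dimensional family that contains the Gaussian copulas. When $g(Y^*)$ has full support, as in the classical model, three values of the instrument identify the entire model under a mild tail condition, and two values do not. When $g(Y^*)$ is bounded, three values fail. Four values with incommensurate spacings then identify the latent distribution, under an overlap condition and a curvature condition that the Gaussian shock satisfies. With smooth primitives and almost every spacing, the latent distribution function can be estimated efficiently at the rate $\sqrt n$. No participation rate has to be near one, and no function has to be analytic.
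\end{abstract}

\maketitle

\section{Introduction}

Wages are recorded only for people who work, and whether a person works depends on the wage on offer (Gronau, 1974; Heckman, 1974). The standard remedy, the Heckman selection model (HSM), combines an instrument with joint normality. An instrument alone gives bounds (Manski, 2003), unless it can push the participation rate to one (Chamberlain, 1986). Instruments met in practice often take a few values and leave many people unobserved at each of them. Must the correction then come from a copula family or a link function chosen by the analyst? This paper shows that it need not.

Let $Y^*$ be the log offered wage, with distribution $F$. It is observed when $D=1(V\le\nu_Z)$ equals one, where $V$ is an unobserved resistance to work and the instrument $Z$ is independent of $(Y^*,V)$. In the HSM the pair $(Y^*,V)$ is normal. The starting point of Chernozhukov, Fern\'andez-Val and Luo (2018, CFL) is to free the marginals and keep the Gaussian copula. For continuous $F$, and after a monotone change of the scale of $V$, this amounts to
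\begin{equation}\label{eq:gauss}
V=\rho\,\Phi^{-1}(F(Y^*))+\sqrt{1-\rho^2}\,\varepsilon,\qquad \varepsilon\sim N(0,1)\text{ independent of }Y^*.
\end{equation}
They show that a binary instrument then identifies $F$.

\medskip\noindent\textbf{The nonparametric HSM.}
Equation \eqref{eq:gauss} makes two claims. The first is that, on some scale, resistance to work is a function of the wage plus independent noise. The second is that the function is a normal score and the noise is normal. We keep the first claim and drop the second:
\begin{equation}\label{eq:model}
D=1\big(\varepsilon\le \nu_Z+g(Y^*)\big),\qquad \varepsilon\sim H,
\end{equation}
where $F$, $g$, $H$ and $\nu$ are all unknown. For example, \eqref{eq:model} holds with $g(y)=y-k(y)$ if the log reservation wage is $k(Y^*)-\nu_Z+\varepsilon$.

The data reveal the joint distribution function of $Y^*$ and $V=\varepsilon-g(Y^*)$ at only a few values of its second argument, whereas $F$ is its limit at infinity. Our three main results show that this is enough.
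\begin{enumerate}
\item If $g(Y^*)$ has full support, three instrument values identify $F$, $g$, $H$ and $\nu$, and hence the whole copula. Two values do not identify $F$ (Theorem \ref{thm:three}).
\item Four values identify $F$ with no information from the tails, provided their spacings are incommensurate. Three values do not (Theorem \ref{thm:four}).
\item With four values the problem is well posed for almost every spacing. The latent distribution has an asymptotically normal and efficient estimator at the parametric rate (Theorems \ref{thm:stable} and \ref{thm:clt}).
\end{enumerate}
The conditions on $H$ are inequalities, and the Gaussian distribution satisfies all of them.

The closest work is CFL, together with its extension to treatment effects by Chernozhukov, Fern\'andez-Val, Han and W\"uthrich (2024). Their general model lets the Gaussian correlation vary with the outcome level, but requires it to agree at the two instrument values. As the latter paper explains, this restriction is specific to the chosen copula family, and it reduces to the Gaussian copula if imposed at every participation rate. Their general model and ours both contain \eqref{eq:gauss}, and neither contains the other. In particular, theirs covers discrete outcomes. Han and Vytlacil (2017) treat other known one-parameter copula families. Arellano and Bonhomme (2017) allow an unknown copula, but need it to be real analytic and the instrument to be continuous. CFL point out that the resulting extrapolation is ill posed.

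Another line of work takes the selection mechanism as known up to an index. Sun et al.\ (2018) identify \eqref{eq:model} when $H$ is known to be logistic, and Zhang et al.\ (2025) use a multiplicative link. Wu and Xin (2024) recover latent distributions from a given selection function. Brinch, Mogstad and Wiswall (2017) use discrete instruments to identify marginal treatment effects that are polynomial in the rank of $V$. For continuous treatments, D'Haultf\oe uille and F\'evrier (2015) and Torgovitsky (2015) obtain nonparametric identification from a discrete instrument by iterating maps that the data identify. We borrow that idea. In our setting the main difficulty is to identify the maps.

\medskip\noindent\textbf{Outline.}
Section \ref{sec:id} studies identification, and Section \ref{sec:est} estimation and inference. Section \ref{sec:concl} concludes. The proofs are in Appendices \ref{app:id} and \ref{app:est}.

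\section{Identification of the Nonparametric Selection Model}\label{sec:id}

\subsection{The Model}
We observe $Z$ and $D$, and also $Y=Y^*$ when $D=1$. Everything in this section can be read conditionally on covariates, which may affect every component freely.

\begin{assumption}[Selection Model]\label{ass:model}
Equation \eqref{eq:model} holds, $Z$ takes each of the values $0,\dots,K-1$ with positive probability, and:
\begin{enumerate}
\item Exclusion: $Z$, $Y^*$ and $\varepsilon$ are mutually independent.
\item Relevance: $\nu_0<\dots<\nu_{K-1}$.
\item Log-concavity: $H>0$, and $h:=\log H$ is strictly concave on $\R$.
\item Continuous sorting: the smallest interval $I$ that contains $g(Y^*)$ almost surely has length $|I|>0$, and each of its subintervals of positive length has positive probability.
\end{enumerate}
\end{assumption}

Part (2) orders the instrument values by their participation rates, which may be arbitrarily close together. Part (3) says that the inverse Mills ratio $m:=h'$ is strictly decreasing. It implies that $h$ is an increasing bijection from $\R$ onto $(-\infty,0)$. Part (4) allows point masses, and $g$ need not be monotone or continuous.

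The data determine the measures
\begin{equation}\label{eq:obs}
P_z(dy):=\Pr(Y\in dy,D=1\mid Z=z)=H(\nu_z+g(y))\,F(dy).
\end{equation}
Two structures $(F,g,H,\nu)$ and $(\tilde F,\tilde g,\tilde H,\tilde\nu)$ are \emph{equivalent} if they generate the same $P_0,\dots,P_{K-1}$. The locations of $g$ and $\nu$ and their common scale can be absorbed in $H$, and we call such a change a \emph{normalization}. Part (4) leaves out constant $g$. That case is recognized by $dP_1/dP_0$ being constant, and it involves no selection bias.

\subsection{Identification with Three Values}
Normalize $(\nu_0,\nu_1,\nu_2)=(-\alpha,0,\beta)$ with $\alpha+\beta=1$. Plotting $\log dP_2/dP_1$ against $\log dP_1/dP_0$ eliminates $F$ and $g$, and reveals an increasing function $\Gamma$ such that
\begin{equation}\label{eq:wave}
h(s+\beta)-h(s)=\Gamma\big(h(s)-h(s-\alpha)\big),\qquad s\in I.
\end{equation}
This single equation determines both $h$ and $\alpha$ under the following condition.

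\begin{assumption}[Full Support]\label{ass:full}
$I=\R$, and $\liminf_{s\to-\infty}|s|^{-1}\log|h(s)|=0$.
\end{assumption}

The second requirement excludes only left tails of $H$ that are doubly exponential or thinner. Model \eqref{eq:gauss} satisfies both requirements whenever $0<|\rho|<1$.

\begin{theorem}[Three Values]\label{thm:three}
Consider the structures that satisfy Assumptions \ref{ass:model} and \ref{ass:full}.
\begin{enumerate}
\item If $K=3$, any two equivalent structures are equal up to normalization.
\item If $K=2$, every structure with $h\in C^2$ and $h''<0$ is equivalent to one with a different $F$.
\end{enumerate}
\end{theorem}

Equation \eqref{eq:wave} is the integrated form of the equation for a travelling wave of a monotone difference scheme, studied by Jennings (1974). As in that literature, the key tool is a maximum principle. The increments of $h$ are unbounded in the Gaussian case, and we give a direct proof.

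\begin{remark}[Marginal Treatment Effects]
Part (1) identifies the distribution of $Y^*$ at every rank of $V$, including ranks at which nobody is ever observed. Suppose that a treatment $D=1(V\le\nu_Z)$ reveals $Y_1$ when $D=1$ and $Y_0$ when $D=0$. Suppose also that each arm satisfies the assumptions, with its own $g$, $H$ and monotone transformation of $V$, as in the Gaussian Roy model with nonzero correlations. Then three instrument values identify the marginal treatment effect on all of $(0,1)$, with no parametric form for it.\qed
\end{remark}

\subsection{Identification with Four Values}
Theorem \ref{thm:three} needs no extreme value of the instrument, but it does use extreme values of $g(Y^*)$, somewhat like D'Haultf\oe uille and Maurel (2013). A fourth value makes this unnecessary.

To see why, let $f$ and $p_z$ be densities of $F$ and $P_z$. Call the outcomes $y_0,\dots,y_3$ \emph{matched} if $g(y_i)-\nu_i$ does not depend on $i$. A person with outcome $y_i$ facing $Z=j$ is then as likely to be selected as a person with outcome $y_j$ facing $Z=i$. Hence
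\begin{equation}\label{eq:ratio}
\frac{f(y_j)}{f(y_i)}=\frac{p_i(y_j)}{p_j(y_i)}.
\end{equation}
Thus matched outcomes reveal ratios of the latent density. They also leave a trace in the data: the $4\times4$ table $p_j(y_i)$ becomes symmetric after its rows are rescaled. This property is known as quasi-symmetry (Caussinus, 1965). We show that, apart from ties, \emph{only} matched outcomes produce it.

\begin{assumption}[Curvature]\label{ass:curv}
On an open interval $J$ containing the closure of $I+[\nu_0,\nu_{K-1}]$, the function $h$ is $C^5$, $m'<0$, and the Schwarzian derivative of the inverse Mills ratio,
\[
S:=\frac{m'''}{m'}-\frac32\Big(\frac{m''}{m'}\Big)^2,
\]
satisfies $S'\neq0$.
\end{assumption}

For bounded $I$, this condition survives every $C^5$-small perturbation of $h$. By the next lemma, it therefore holds in a full neighborhood of the Gaussian shock.

\begin{lemma}[Gaussian Shock]\label{lem:gauss}
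If $H=\Phi$, then $m'<0$ and $S'<0$ on $\R$.
\end{lemma}

\begin{lemma}[Four-Point Lemma]\label{lem:four}
Let $h$ be $C^5$ on an open interval $J$, with $m'<0$ and $S'\ne0$. Let $\nu_0<\dots<\nu_3$ and $t_0<\dots<t_3$ satisfy $t_i+\nu_j\in J$. If there are constants $c_i$ such that $h(t_i+\nu_j)+c_i$ is symmetric in $(i,j)$, then $t_i-\nu_i$ does not depend on $i$.
\end{lemma}

The lemma is global, and it does not require $h$ or $\nu$ to be known. Chaining the ratios \eqref{eq:ratio} over matched outcomes gives the main identification result.

\begin{theorem}[Four Values]\label{thm:four}
Normalize $\nu_0=0$ and $\nu_{K-1}=1$ in every structure. Let $(F,g,H,\nu)$ satisfy Assumptions \ref{ass:model} and \ref{ass:curv}, with $|I|>2$.
\begin{enumerate}
\item Let $K=4$, and take any equivalent structure that satisfies Assumption \ref{ass:model} with $|\tilde I|>1$.
\begin{enumerate}
\item If $\nu_1$ or $\nu_2$ is irrational, then $\tilde F=F$ and $\tilde\nu=\nu$. After a location normalization, $\tilde g=g$ almost surely and $\tilde H=H$ on $I+[0,1]$.
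\item If $\nu_1$ and $\nu_2$ are rational with least common denominator $q$, then $|\log d\tilde F/dF|\le m(\sup I)/q$, where $m(+\infty)=0$.
\end{enumerate}
\item If $K=3$ and $I$ is bounded, there is an equivalent structure with $\tilde F\ne F$ that satisfies Assumptions \ref{ass:model} and \ref{ass:curv} with $|\tilde I|>2$.
\end{enumerate}
\end{theorem}

The competing structure in part (1) faces no smoothness, curvature or tail condition. The overlap conditions on $|I|$ and $|\tilde I|$ say that the outcome moves the selection index by more than the instrument does. They hold automatically when $g(Y^*)$ is unbounded. Part (1b) shows that rational spacings do little harm when $q$ is large, and none when $I$ is unbounded above.

\begin{remark}[The Role of Curvature]
Assumption \ref{ass:curv} cannot simply be dropped. Let $H$ be logistic, so that $S\equiv-1/2$, and let $I$ be bounded. For small $\eta>0$ put $e^{-\tilde\nu_z}=e^{-\nu_z}+\eta$ and $e^{\tilde g}=e^{g}-\eta$. Then $H(\tilde\nu_z+\tilde g)=(1-\eta e^{-g})H(\nu_z+g)$. Hence $d\tilde F\propto dF/(1-\eta e^{-g})$ fits the data for any $K$, with $\tilde H$ a constant multiple of $H$ on the relevant range. When $I=\R$, the logistic shock is covered by Theorem \ref{thm:three}.\qed
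\end{remark}

\section{Econometrics of the Nonparametric Selection Model}\label{sec:est}

\subsection{Regularity Conditions and Stability}
Let $K=4$, $\nu_0=0$ and $\nu_3=1$. Write $\langle x\rangle$ for the distance from $x$ to the nearest integer.

\begin{assumption}[Estimation]\label{ass:est}
(1) Smoothness: $Y^*$ has a density $f$ on $[0,1]$; $f,g\in C^5[0,1]$; $f>0$ and $g'>0$; $g(0)=0$; and $L:=g(1)>2$. (2) Spacing:
\[
\sum_{k\ge1}\frac{1}{k^2\,(\langle k\nu_1\rangle^2+\langle k\nu_2\rangle^2)}<\infty.
\]
\end{assumption}

Negative sorting is handled by replacing $Y^*$ with $1-Y^*$. Part (2) holds for almost every $(\nu_1,\nu_2)$. Indeed, under the uniform distribution on the unit square, $R_k:=\langle k\nu_1\rangle^2+\langle k\nu_2\rangle^2$ satisfies $\Pr(R_k\le x)\le\pi x$. So $R_k>k^{-2}$ eventually, by the Borel--Cantelli lemma, and $\Ep\min(R_k^{-1},k^2)\le1+2\pi\log k$.

Write $\theta=(f,g,h,\nu)$ for the true structure and $p_z(y;\theta)=f(y)\exp h(g(y)+\nu_z)$. Given a constant $M$, let $\Theta$ consist of the $\tilde\theta=(\tilde f,\tilde g,\tilde h,\tilde\nu)$ such that:
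\begin{itemize}
\item $\tilde f,\tilde g\in C^5[0,1]$ and $\tilde h\in C^5[0,M+1]$ have $C^5$ norms at most $M$;
\item $\tilde f$, $\tilde g'$, $-\tilde h$ and the gaps $\tilde\nu_{z+1}-\tilde\nu_z$ are at least $1/M$;
\item $\int\tilde f=1$, $\tilde g(0)=0$, $\tilde g(1)\ge2$, $\tilde\nu_0=0$ and $\tilde\nu_3=1$.
\end{itemize}
The values of $h$ beyond $L+1$ are irrelevant, so $\theta\in\Theta$ for all large $M$. We fix such an $M$.

A \emph{direction} is a tuple $v=(\dot f,\dot g,\dot h,\dot\nu)$ with $C^1$ functional components, $\int\dot f=0$, $\dot g(0)=0$ and $\dot\nu_0=\dot\nu_3=0$. Let $\|v\|$ be $|\dot\nu|$ plus the sum of the three $C^1$ norms. The derivative of $p_z$ in the direction $v$ is
\[
\dot p_z(\theta,v)=p_z(\cdot\,;\theta)\big\{\dot f/f+\dot h(g+\nu_z)+h'(g+\nu_z)(\dot g+\dot\nu_z)\big\}.
\]
When we form $\tilde\theta-\theta$, we choose the irrelevant values of $h$ so that $\tilde h-h$ is $C^1$ and is affine on $[L+1,M+1]$.

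\begin{theorem}[Well-Posedness]\label{thm:stable}
Under Assumptions \ref{ass:model}, \ref{ass:curv} and \ref{ass:est}, there is a constant $C=C(\theta,M)$ such that, for all $\tilde\theta\in\Theta$ and $\delta:=\max_z\|p_z(\cdot\,;\tilde\theta)-p_z(\cdot\,;\theta)\|_\infty$,
\[
\sup_y|\tilde F(y)-F(y)|\le C\delta\qquad\text{and}\qquad\|\tilde\theta-\theta\|\le C\delta^{2/3}.
\]
\end{theorem}

\subsection{Estimation}
We observe a random sample of size $n$. The target is $\Psi=\Ep\,a(Y^*)$ for a function $a$ of bounded variation. This covers $F(y)$ and all moments. Let $\pi_z=\Pr(Z=z)$. For $\varphi=(\varphi_0,\dots,\varphi_3)\in L^2[0,1]^4$, define
\[
\sigma^2(\varphi;\theta,\pi)=\sum_z\frac1{\pi_z}\Big\{\int\varphi_z^2\,p_z(\cdot\,;\theta)-\Big(\int\varphi_z\,p_z(\cdot\,;\theta)\Big)^2\Big\}.
\]
A density in $C^5[0,1]$ can be estimated with uniform error $O_P((\log n/n)^{5/11})$, for instance by projection on boundary-corrected wavelets (Gin\'e and Nickl, 2016, Chapter 5). Let $\hat p_z$ be estimators of $p_z$ with this rate.

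\begin{algorithm}[Debiased Minimum Distance]\label{alg}
Split the sample into two halves.
\begin{enumerate}
\item From the first half, compute $\hat p_z$ and the frequencies $\hat\pi_z$. Choose $\hat\theta\in\Theta$ to minimize $\max_z\|p_z(\cdot\,;\hat\theta)-\hat p_z\|_\infty$ up to $1/n$.
\item Choose $\hat\varphi$ to minimize $\sigma^2(\varphi;\hat\theta,\hat\pi)$ subject to
\begin{equation}\label{eq:balance}
\Big|\int a\dot f-\sum_z\int\varphi_z\,\dot p_z(\hat\theta,v)\Big|\le n^{-3/10}\|v\|\quad\text{for all directions }v.
\end{equation}
Set $\hat\varphi=0$ if the constraint is infeasible.
\item With $\mathbb E_z$ the average over second-half observations that have $Z=z$, compute
\[
\int a\hat f+\sum_z\Big\{\mathbb E_z[D\hat\varphi_z(Y)]-\int\hat\varphi_z\,p_z(\cdot\,;\hat\theta)\Big\}.
\]
\end{enumerate}
Repeat with the halves exchanged, and let $\hat\Psi$ be the average of the two results.
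\end{algorithm}

Minimizers are chosen measurably. Steps (2) and (3) apply the debiasing method of Hirshberg and Wager (2021) and Chernozhukov, Newey and Singh (2022). What has to be proved here is that square-integrable weights satisfying \eqref{eq:balance} exist and stay bounded in norm.

\subsection{Inference}

\begin{theorem}[Root-$n$ Efficiency]\label{thm:clt}
Under Assumptions \ref{ass:model}, \ref{ass:curv} and \ref{ass:est}, there is $\varphi^*\in L^2[0,1]^4$ such that
\[
\sqrt n(\hat\Psi-\Psi)=\frac1{\sqrt n}\sum_{i=1}^n\frac1{\pi_{Z_i}}\Big\{D_i\varphi^*_{Z_i}(Y_i)-\int\varphi^*_{Z_i}p_{Z_i}\Big\}+o_P(1)\leadsto N(0,\sigma_*^2),
\]
where $\sigma_*^2=\sigma^2(\varphi^*;\theta,\pi)$. This variance is the semiparametric efficiency bound in the model defined by Assumptions \ref{ass:model}, \ref{ass:curv} and \ref{ass:est}(1). It is consistently estimated by $\sigma^2(\hat\varphi;\hat\theta,\hat\pi)$.
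\end{theorem}

The theorem justifies the usual Wald intervals when $\sigma_*>0$, and the expansion gives joint normality for any finite set of targets. If $Y^*$ is unbounded, one can replace $D$ by $D\,1(Y\in\mathcal Y)$ for a compact interval $\mathcal Y$. In \eqref{eq:obs} this conditions $F$ on $\mathcal Y$ and adds a constant to $h$. The results then apply to the law of $Y^*$ given $Y^*\in\mathcal Y$, whenever that law satisfies Assumption \ref{ass:est}.

\section{Conclusion}\label{sec:concl}

The Gaussian copula in the Heckman selection model combines an additive structure with a functional form. We have shown that the additive structure, together with shape restrictions, identifies the latent distribution from a discrete instrument. Three values are necessary and sufficient when the tails can be used. Four are needed when they cannot, and four generically give inference at the parametric rate. Our estimation theory covers compactly supported outcomes without covariates, and it holds pointwise in the structure. We claim no rate for the three-value case, and we have not studied computation or finite-sample performance.

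\section*{References}
{\small\parindent0pt\parskip2pt

Arellano, M., and S. Bonhomme (2017): ``Quantile selection models with an application to understanding changes in wage inequality,'' \emph{Econometrica}, 85, 1--28.

Brinch, C., M. Mogstad, and M. Wiswall (2017): ``Beyond LATE with a discrete instrument,'' \emph{Journal of Political Economy}, 125, 985--1039.

Caussinus, H. (1965): ``Contribution \`a l'analyse statistique des tableaux de corr\'elation,'' \emph{Annales de la Facult\'e des Sciences de Toulouse}, 29, 77--183.

Chamberlain, G. (1986): ``Asymptotic efficiency in semi-parametric models with censoring,'' \emph{Journal of Econometrics}, 32, 189--218.

Chernozhukov, V., I. Fern\'andez-Val, S. Han, and K. W\"uthrich (2024): ``Estimating causal effects of discrete and continuous treatments with binary instruments,'' arXiv:2403.05850.

Chernozhukov, V., I. Fern\'andez-Val, and S. Luo (2018): ``Distribution regression with sample selection and UK wage decomposition,'' arXiv:1811.11603.

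Chernozhukov, V., W. Newey, and R. Singh (2022): ``Automatic debiased machine learning of causal and structural effects,'' \emph{Econometrica}, 90, 967--1027.

D'Haultf\oe uille, X., and P. F\'evrier (2015): ``Identification of nonseparable triangular models with discrete instruments,'' \emph{Econometrica}, 83, 1199--1210.

D'Haultf\oe uille, X., and A. Maurel (2013): ``Another look at the identification at infinity of sample selection models,'' \emph{Econometric Theory}, 29, 213--224.

Gin\'e, E., and R. Nickl (2016): \emph{Mathematical Foundations of Infinite-Dimensional Statistical Models}. Cambridge University Press.

Gronau, R. (1974): ``Wage comparisons: a selectivity bias,'' \emph{Journal of Political Economy}, 82, 1119--1143.

Han, S., and E. Vytlacil (2017): ``Identification in a generalization of bivariate probit models with dummy endogenous regressors,'' \emph{Journal of Econometrics}, 199, 63--73.

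Heckman, J. (1974): ``Shadow prices, market wages, and labor supply,'' \emph{Econometrica}, 42, 679--694.

Hirshberg, D., and S. Wager (2021): ``Augmented minimax linear estimation,'' \emph{Annals of Statistics}, 49, 3206--3227.

Jennings, G. (1974): ``Discrete shocks,'' \emph{Communications on Pure and Applied Mathematics}, 27, 25--37.

Karlin, S. (1968): \emph{Total Positivity}. Stanford University Press.

Manski, C. (2003): \emph{Partial Identification of Probability Distributions}. Springer.

Ovsienko, V., and S. Tabachnikov (2005): \emph{Projective Differential Geometry Old and New}. Cambridge University Press.

Sun, B., L. Liu, W. Miao, K. Wirth, J. Robins, and E. Tchetgen Tchetgen (2018): ``Semiparametric estimation with data missing not at random using an instrumental variable,'' \emph{Statistica Sinica}, 28, 1965--1983.

Torgovitsky, A. (2015): ``Identification of nonseparable models using instruments with small support,'' \emph{Econometrica}, 83, 1185--1197.

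van der Vaart, A. (1998): \emph{Asymptotic Statistics}. Cambridge University Press.

Wu, F., and Y. Xin (2024): ``Estimating nonseparable selection models: a functional contraction approach,'' arXiv:2411.01799.

Zhang, Y., et al.\ (2025): ``A multiplicative instrumental variable model for data missing not-at-random,'' arXiv:2509.22499.

}

\appendix

\section{Proofs of Results in Section \ref{sec:id}}\label{app:id}

\subsection{Equivalent Structures}

\begin{lemma}\label{lem:match}
Two structures satisfying Assumption \ref{ass:model} are equivalent if and only if there are an increasing homeomorphism $T:I\to\tilde I$ and a continuous $c:I\to\R$ such that $\tilde g=T\circ g$ almost surely, $d\tilde F=e^{-c\circ g}dF$, and
\begin{equation}\label{eq:match}
\tilde h(T(s)+\tilde\nu_z)=h(s+\nu_z)+c(s)\qquad\text{for all }s\in I\text{ and all }z.
\end{equation}
\end{lemma}

\begin{proof}
Sufficiency follows from \eqref{eq:obs}. For necessity, $F$ and $\tilde F$ have the same null sets because $H,\tilde H>0$. The function $A(s)=h(s+\nu_1)-h(s+\nu_0)$ is continuous and strictly decreasing, and so is its counterpart $\tilde A$. Almost surely $A\circ g=\log dP_1/dP_0=\tilde A\circ\tilde g$. Hence $A(I)=\tilde A(\tilde I)$, and we take $T=\tilde A^{-1}\circ A$. Define $c$ by \eqref{eq:match} at $z=0$. Then \eqref{eq:obs} gives $d\tilde F=e^{-c\circ g}dF$. It also gives \eqref{eq:match} on a dense subset of $I$, and continuity does the rest.
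\end{proof}

\subsection{Proof of Theorem \ref{thm:three}}

\textbf{Part (1).} Normalize $\nu=(-\alpha,0,\beta)$ with $\alpha+\beta=1$, and likewise $\tilde\nu$. Put $a(s)=h(s)-h(s-\alpha)$ and $b(s)=h(s+\beta)-h(s)$, and define $\tilde a,\tilde b$ in the same way. All four functions are positive and strictly decreasing. By Lemma \ref{lem:match}, $\tilde a\circ T=a$ and $\tilde b\circ T=b$ for a homeomorphism $T$ of $\R$. Consequently, for all $s$ and $t$,
\begin{equation}\label{eq:sign}
\operatorname{sign}\{\tilde a(t)-a(s)\}=\operatorname{sign}\{T(s)-t\}=\operatorname{sign}\{\tilde b(t)-b(s)\}.
\end{equation}

\emph{Step 1: the spacing.} Let $m$ be the right derivative of $h$. There are $s_n\to-\infty$ with $m(s_n-2)/m(s_n+1)\to1$. Otherwise $m(s-3)\ge\kappa m(s)$ for some $\kappa>1$ and all very negative $s$, so $|h|$ would grow at least exponentially, against Assumption \ref{ass:full}. Thus $b/a\to\beta/\alpha$ uniformly on $[s_n-1,s_n]$. Concavity gives $b/a\le\beta/\alpha$ everywhere, so $\sup b/a=\beta/\alpha$. The same holds for the other structure, and the two suprema are equal. Hence $\tilde\alpha=\alpha$.

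\emph{Step 2: a maximum principle.} Let $\omega(s)=\tilde h^{-1}(h(s))-s$ be the horizontal gap between the graphs. We claim that, for every $r$, the supremum and infimum of $\omega$ over $[r-\alpha,\infty)$ are attained in $[r-\alpha,r]$.

Let $\tau=\max_{[r-\alpha,r]}\omega$ and $\psi(s)=\tilde h(s+\tau)-h(s)$. Then $\psi\ge0$ on $[r-\alpha,r]$, and $\psi(s)\to0$ as $s\to\infty$. If $\psi$ is negative somewhere on $[r-\alpha,\infty)$, it has a leftmost minimizer $s$ there, and $s>r$. Then $\psi(s-\alpha)>\psi(s)$ and $\psi(s+\beta)\ge\psi(s)$. These say that $\tilde a(s+\tau)<a(s)$ and $\tilde b(s+\tau)\ge b(s)$, contradicting \eqref{eq:sign}. So $\psi\ge0$, that is $\omega\le\tau$, on $[r-\alpha,\infty)$. The infimum is treated in the same way.

\emph{Step 3: the gap is constant.} By Step 2, $\omega(s+\beta)-\omega(s)$ is nonpositive at a maximizer of $\omega$ over $[s_n-\alpha,s_n]$ and nonnegative at a minimizer. It therefore vanishes at some $r_n$ in that interval. Put $t_n=r_n+\omega(r_n)$. Then $\tilde h(t_n)=h(r_n)$ and $\tilde b(t_n)=b(r_n)$, so $\tilde a(t_n)=a(r_n)$ by \eqref{eq:sign}. It follows that
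\[
k(x)=\frac{h(r_n-\alpha+x)-h(r_n-\alpha)}{a(r_n)+b(r_n)},\qquad
\tilde k(x)=\frac{\tilde h(t_n-\alpha+x)-h(r_n-\alpha)}{a(r_n)+b(r_n)}
\]
are concave increasing bijections of $[0,1]$. Both equal $a(r_n)/(a(r_n)+b(r_n))=:\alpha+\eta_n$ at $x=\alpha$, and $\eta_n\to0$ by Step 1.

The concave functions $k(x)-x$ and $\tilde k(x)-x$ vanish at $0$ and $1$. So both lie in $[0,\eta_n']$, where $\eta_n'=\eta_n/\min(\alpha,\beta)$. Hence
\[
|\omega(r_n-\alpha+x)-\omega(r_n)|=|\tilde k^{-1}(k(x))-x|\le\eta_n',\qquad x\in[0,1].
\]
By Step 2, $|\omega-\omega(r_n)|\le\eta_n'$ on all of $[r_n-\alpha,\infty)$. Since $r_n\to-\infty$ and $\eta_n'\to0$, the function $\omega$ is constant. After a translation $\tilde h=h$. Then $T$ is the identity and $c=0$, so $\tilde g=g$ and $\tilde F=F$.

\medskip\noindent\textbf{Part (2).} Normalize $\nu=\tilde\nu=(0,1)$. Let $\zeta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For small $\eta_1,\eta_2\ge0$, put $R(t)=t+\eta_1\zeta(t)-\eta_2\zeta(t-10)$ and $\tilde h=h\circ R$. This is a strictly concave log distribution function with the same left tail as $h$. The functions $A,\tilde A$ in the proof of Lemma \ref{lem:match} have the same range. So \eqref{eq:match} holds with $T=\tilde A^{-1}\circ A$ and $c=h\circ R\circ T-h$.

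Let $t=T(s)$, so that $A(s)=h(R(t+1))-h(R(t))$. Comparing this with $A(R(t))$ shows that $R(t)-s$, and hence $c(s)$, has the sign of $R(t+1)-R(t)-1$. Thus $c$ vanishes outside a fixed compact set and depends continuously on $(\eta_1,\eta_2)$. It is not identically zero unless $\eta_1=\eta_2=0$. It is nonnegative at $(\eta,0)$ and nonpositive at $(0,\eta)$. Somewhere on the segment between these two points $\int e^{-c\circ g}dF=1$, and there we take $d\tilde F=e^{-c\circ g}dF$ and $\tilde g=T\circ g$.\qed

\subsection{Proof of Lemma \ref{lem:gauss}}
For any $h$ with $h''<0$, put $w=-h''$ and $\ell=\log w$. Then $S=\ell''-\ell'^2/2$, so
\begin{equation}\label{eq:kappa}
S'=\ell'''-\ell'\ell''=w\cdot(\ell''/w)'.
\end{equation}
Now let $H=\Phi$. Put $u=s+m>0$, $q=u^2$ and $v=u'$. Here $w=mu>0$, and $v=1-w>0$ is the variance of a truncated normal variable. From $m'=-mu$ we obtain
\[
\ell'=(v-q)/u,\qquad uv'=(1-v)(q-v),\qquad uq'=2qv,\qquad \ell''=1-2v-v/q.
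\]
Substitution gives $u^3S'=N:=2v^2+(1+q)(v-q)$, and then
\[
uN'=(5v-6q-1)N-6(q-v)^2(1+q+v).
\]
At a zero of $N$ we have $q\neq v$, so $N'<0$. Thus, if $N(s_0)\ge0$ for some $s_0$, then $N>0$ on $(-\infty,s_0)$. As $s\to-\infty$, the expansion $m=|s|+|s|^{-1}+O(|s|^{-3})$ shows that $q$, $v$ and $N$ tend to $0$. The last display then gives $N'<0$ for all very negative $s$. A positive decreasing function cannot tend to $0$ at $-\infty$. Hence $N<0$ everywhere.\qed

\subsection{Proof of Lemma \ref{lem:four}}
Replacing $h(s)$, $t_i$, $\nu_i$ by $h(-s)$, $-t_{3-i}$, $-\nu_{3-i}$ if necessary, we may assume $S'>0$. By \eqref{eq:kappa}, $\ell''/w$ is then strictly increasing.

A \emph{triple} is $x_1\le x_2\le x_3$ with $x_1<x_3$. Vectors are ordered coordinatewise. A function $\psi$ is \emph{single crossing} if $\psi(x)\ge0$, $x'\ge x$ and $x'\neq x$ imply $\psi(x')>0$. Over a degenerate interval, an average means a point value and a chord means a tangent. The first auxiliary result is a case of variation diminishing (Karlin, 1968).

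\begin{lemma}\label{lem:sc}
Let $(X(s),Y(s))$ be a $C^2$ curve with $X'>0$, and let $(Y'/X')'$ be single crossing. Then the slope of the chord over $[s_2,s_3]$ minus the slope of the chord over $[s_1,s_2]$ is a single crossing function of the triple $(s_1,s_2,s_3)$.
\end{lemma}

\begin{proof}
Reparametrize so that $X(s)=s$. The difference of slopes is $\int Y''B$, where $B$ is the tent function with support $[s_1,s_3]$ and peak $1$ at $s_2$. Any larger triple is reached by raising $s_3$, then $s_2$, then $s_1$. Each such move replaces $B$ by a tent $B_+$, and by inspection $B_+/B\in[0,\infty]$ is nondecreasing and nonconstant on the union of the supports.

Suppose $\int Y''B\ge0$. If $Y''>0$ to the right of $s_1$, then $\int Y''B_+>0$. Otherwise $Y''$ changes sign at some $s_*\in(s_1,s_3)$. With $\xi=B_+(s_*)/B(s_*)$, the function $Y''(B_+-\xi B)$ is nonnegative, and positive on an interval. So $\int Y''B_+>\xi\int Y''B\ge0$.
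\end{proof}

Let $\mu$ be the measure on the plane with density $w(x+y)$. A \emph{block} is a pair of triples $(r,v)$ with all $r_i+v_j\in J$. For $i,j\in\{1,2\}$, let $W_{ij}$ be the $\mu$-mass of the cell $[r_i,r_{i+1}]\times[v_j,v_{j+1}]$, and let $\bar w_{ij}$ be the average density on it. With $\chi(x)=(1-e^{-x})/x$ and $\chi(0)=1$, define
\[
\Delta_\lambda(r,v)=\bar w_{11}\bar w_{22}\,\chi(\lambda W_{11})\chi(\lambda W_{22})-\bar w_{12}\bar w_{21}\,\chi(-\lambda W_{12})\chi(-\lambda W_{21}).
\]

\begin{lemma}\label{lem:block}
For every block there is $\lambda\in\R$ with $\Delta_\lambda=0$. For every $\lambda$, the function $\Delta_\lambda$ is single crossing on blocks.
\end{lemma}

\begin{proof}
The function $\chi$ decreases from $\infty$ to $0$, and some $W_{ij}$ is positive. So the ratio of the two products in $\Delta_\lambda$ runs from $\infty$ to $0$ as $\lambda$ increases. This gives the first claim.

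Since $\Delta_\lambda(r,v)=\Delta_\lambda(v,r)$, it suffices to prove single crossing in $r$ for fixed $v$. Let $\bar w_j(x)$ be the average of $w(x+\cdot)$ over $[v_j,v_{j+1}]$, and put $A_j(x)=h(x+v_{j+1})-h(x+v_j)$. Define a curve by
\[
X'=\bar w_1e^{-\lambda A_1},\qquad Y'=\bar w_2e^{\lambda A_2}.
\]
We have $A_j'=-(v_{j+1}-v_j)\bar w_j$. Hence the averages of $X'$ over $[r_1,r_2]$ and $[r_2,r_3]$ are $e^{-\lambda A_1(r_2)}$ times $\bar w_{11}\chi(\lambda W_{11})$ and $\bar w_{21}\chi(-\lambda W_{21})$. Those of $Y'$ are $e^{\lambda A_2(r_2)}$ times $\bar w_{12}\chi(-\lambda W_{12})$ and $\bar w_{22}\chi(\lambda W_{22})$. So $\Delta_\lambda$ has the sign of the difference of chord slopes of $(X,Y)$ at $r$. By Lemma \ref{lem:sc}, it remains to show that $(\log Y'-\log X')'$ is single crossing.

Consider the second curve $s\mapsto(-m(s),\,w(s)-\lambda m(s)^2)$. Its slope is $\ell'+2\lambda m$, whose derivative $w\cdot(\ell''/w-2\lambda)$ is single crossing. Write $m_j=m(x+v_j)$. The chord of this curve over $[x+v_j,x+v_{j+1}]$ has slope $(\log\bar w_j)'(x)+\lambda(m_j+m_{j+1})$. The difference of the two slopes is
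\[
(\log\bar w_2)'-(\log\bar w_1)'+\lambda(m_3-m_1)=(\log Y'-\log X')'.
\]
By Lemma \ref{lem:sc} again, this is single crossing in $x$.
\end{proof}

We now prove Lemma \ref{lem:four}. Its hypothesis is unchanged when $t$ and $\nu$ are exchanged and $c_i$ is replaced by $-c_i$. So we may assume $d_0:=t_0-\nu_0\le d_3:=t_3-\nu_3$. Taking double differences in the hypothesis gives
\begin{equation}\label{eq:symm}
\mu([t_i,t_j]\times[\nu_k,\nu_l])=\mu([t_k,t_l]\times[\nu_i,\nu_j]),\qquad i\le j,\ k\le l.
\end{equation}

\emph{Step 1: interpolation.} Define an increasing $C^1$ bijection $\tau:[\nu_0,\nu_3]\to[t_0,t_3]$ by
\[
\mu([t_0,\tau(x)]\times[\nu_0,\nu_3])=\mu([t_0,t_3]\times[\nu_0,x]).
\]
By \eqref{eq:symm}, $\tau(\nu_i)=t_i$. If $d_0=d_3$, the solution is $\tau(x)=x+d_0$ and we are done. Assume $d_0<d_3$; we derive a contradiction. Differentiation gives
\begin{equation}\label{eq:tau}
\tau'(x)=\int_{t_0}^{t_3}w(t+x)\,dt\Big/\int_{\nu_0}^{\nu_3}w(\tau(x)+y)\,dy.
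\end{equation}
Put $d(x)=\tau(x)-x$. Whenever $d(x)\in[d_0,d_3]$, the denominator integrates $w$ over a proper subinterval of the range in the numerator, so $d'(x)>0$. Since $d$ starts at $d_0$ and ends at $d_3$, it never leaves $[d_0,d_3]$. Hence $d$ is strictly increasing.

For subintervals $A,B$ of $[\nu_0,\nu_3]$, put $\mathsf M(A,B)=\mu(\tau(A)\times B)$ and $\mathsf N(A,B)=\mathsf M(A,B)-\mathsf M(B,A)$. Then $\mathsf N$ is antisymmetric and additive in each argument, and $\mathsf N(A,[\nu_0,\nu_3])=0$. Define
\[
e(x,x')=\mathsf N([x,x'],[\nu_0,x]),\qquad \nu_1\le x\le x'\le\nu_2.
\]
By \eqref{eq:symm}, $e(\nu_1,\nu_2)=0$. We show instead that $e(x,x')>0$ whenever $x<x'$.

\emph{Step 2: two ordered blocks.} Take $\nu_1\le x\le x'\le x''\le\nu_2$. Let $A=[\nu_0,x]$, $B=[x,x']$, $C=[x',x'']$ and $E=[x'',\nu_3]$. Define the blocks
\begin{align*}
\mathcal B^+&:\quad r=(\tau(x'),\tau(x''),t_3),&v&=(\nu_0,x,x'),\\
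\mathcal B^-&:\quad r=(x',x'',\nu_3)+d(x'),&v&=(t_0,\tau(x),\tau(x'))-d(x').
\end{align*}
The masses $W_{11},W_{12},W_{21},W_{22}$ of $\mathcal B^+$ are $\mathsf M(C,A)$, $\mathsf M(C,B)$, $\mathsf M(E,A)$, $\mathsf M(E,B)$. Those of $\mathcal B^-$ are the same with the arguments of $\mathsf M$ exchanged. Since $d$ is strictly increasing, $\mathcal B^+\ge\mathcal B^-$ and $\mathcal B^+\neq\mathcal B^-$. By Lemma \ref{lem:block}, there is $\lambda$ with
\begin{equation}\label{eq:compare}
\Delta_\lambda(\mathcal B^+)>0=\Delta_\lambda(\mathcal B^-).
\end{equation}

\emph{Step 3: $e$ is positive near the diagonal.} Take $x=x'=x''$. Let $P_A=\int_Aw(\tau(x)+y)\,dy$ and $Q_A=\int_{\tau(A)}w(t+x)\,dt$, and define $P_E,Q_E$ likewise. The only nonzero mass is $W_{21}$. It has the same value $W$ in both blocks, because $\mathsf N(E,A)=-\mathsf N(A,A)=0$. Multiplying each side of \eqref{eq:compare} by the area of its $(2,1)$ cell gives
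\[
P_AQ_E>w(\tau(x)+x)\,W\chi(-\lambda W)=Q_AP_E.
\]
By \eqref{eq:tau}, $\tau'(x)=(Q_A+Q_E)/(P_A+P_E)$. So the derivative of $e(x,\cdot)$ at $x$, which is $\tau'(x)P_A-Q_A$, is positive. The function $e$ is $C^1$ and vanishes on the diagonal. By compactness, there is $\epsilon>0$ such that $e(x,x')>0$ whenever $0<x'-x\le\epsilon$.

\emph{Step 4: doubling.} Take $x<x'<x''$, and write $e_1=e(x,x')$, $e_2=e(x',x'')$ and $e_3=e(x,x'')$. The properties of $\mathsf N$ give
\[
\mathsf N(C,A)=e_3-e_1,\quad \mathsf N(E,B)=e_3-e_2,\quad \mathsf N(C,B)=e_1+e_2-e_3,\quad \mathsf N(E,A)=-e_3.
\]
Suppose $e_1,e_2>0$ but $e_3\le0$. Then $W_{11}$ and $W_{22}$ are smaller in $\mathcal B^+$ than in $\mathcal B^-$, while $W_{12}$ and $W_{21}$ are at least as large. For a block with no ties, $\Delta_\lambda$ is a positive multiple of
\[
\psi_\lambda(W_{11})\psi_\lambda(W_{22})-\psi_{-\lambda}(W_{12})\psi_{-\lambda}(W_{21}),\qquad \psi_\lambda(W):=W\chi(\lambda W)=\int_0^We^{-\lambda y}\,dy.
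\]
Each $\psi_\lambda$ is positive and increasing, so this contradicts \eqref{eq:compare}. Hence $e_1,e_2>0$ implies $e_3>0$.

Taking $x'$ to be the midpoint, we can therefore double $\epsilon$ in Step 3. After finitely many doublings, $e(\nu_1,\nu_2)>0$. This is the desired contradiction.\qed

\subsection{Proof of Theorem \ref{thm:four}}

\textbf{Part (1).} Take $T$ and $c$ from Lemma \ref{lem:match}. Let $U=\{u:u,u+1\in I\}$ and define $\tilde U$ likewise. Both are intervals of positive length. For $\tilde u\in\tilde U$, put $t_i=T^{-1}(\tilde u+\tilde\nu_i)$. By \eqref{eq:match},
\[
h(t_i+\nu_j)+c(t_i)=\tilde h(\tilde u+\tilde\nu_i+\tilde\nu_j),
\]
which is symmetric in $(i,j)$. Lemma \ref{lem:four} gives $t_i=t_0+\nu_i$, and symmetry then gives $c(t_i)=c(t_0)$.

As $\tilde u$ decreases to $\inf\tilde U$, $t_0$ tends to $\inf I$. As $\tilde u$ increases to $\sup\tilde U$, $t_3=t_0+1$ tends to $\sup I$. So $t_0$ covers the interior of $U$, and by continuity
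\begin{equation}\label{eq:period}
T(u+\nu_j)=T(u)+\tilde\nu_j,\qquad c(u+\nu_j)=c(u),\qquad u\in U.
\end{equation}
The case $j=3$ shows that $T(s)-s$ and $c(s)$ extend to continuous $1$-periodic functions on $\R$. Since $|U|>1$, \eqref{eq:period} then holds for all real $u$. Integrating its first identity over a period gives $\tilde\nu_j=\nu_j$. So $T(s)-s$ and $c(s)$ have the periods $1$, $\nu_1$ and $\nu_2$. Also $c$ has a zero, because $\int e^{-c\circ g}dF=1$.

In case (a) the periods generate a dense subgroup of $\R$. Hence $T$ is a translation and $c=0$, which gives all the claims.

In case (b), $c$ has period $1/q$. Let $[s,s+1/q]\subset I$. On this interval $c$ is the difference of the increasing functions $\tilde h(T(\cdot)+1)$ and $h(\cdot+1)$. They have the same total increase, which is at most $m(s+1)/q$. This number therefore bounds the oscillation of $c$, and hence $|c|$. Let $s$ increase to $\sup I-1/q$, and use that $m$ decreases to $0$.

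\medskip\noindent\textbf{Part (2).} Normalize $\nu=(-\alpha,0,\beta)$ with $\alpha+\beta=1$, and let $I$ have closure $[0,L]$. Let $a,b$ be as in the proof of Theorem \ref{thm:three}. Choose $\epsilon>0$ with $[-\alpha-2\epsilon,L+\beta+2\epsilon]\subset J$. Then $\Gamma=b\circ a^{-1}$ is $C^5$ on a neighborhood of $a([0,L+\epsilon])$.

Fix $s_*\in(0,\min(\alpha,\beta))$ and a smooth $\zeta$ with compact support in $(-\alpha,0)$ and $\zeta(s_*-\alpha)\ne0$. Set $\tilde h=h+\eta\zeta$ on $[-\alpha-\epsilon,\beta]$, and extend it by
\[
\tilde h(t+\beta)=\tilde h(t)+\Gamma\big(\tilde h(t)-\tilde h(t-\alpha)\big),\qquad 0<t\le L+\epsilon.
\]
For $t$ near $0$ this formula returns $h(t+\beta)$, so there is no break at $\beta$. The extension takes finitely many steps. For small $\eta\neq0$ it is therefore well defined and $C^5$, and it tends to $h$ in $C^5$ as $\eta\to0$.

For small $\eta$, the map $T=\tilde a^{-1}\circ a$ fixes $0$, is close to the identity, and sends $[0,L]$ into $[0,L+\epsilon)$. The recursion gives $\tilde b\circ T=b$. So \eqref{eq:match} holds with $\tilde\nu=\nu$ and $c=\tilde h\circ T-h$, and $c(0)=0$. Since $\tilde a(s_*)\ne a(s_*)$, we have $T(s_*)\ne s_*$. Since $\tilde h=h$ on $[0,\beta]$, it follows that $c(s_*)\ne0$. Thus $c$ is not constant.

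Add the same small constant to $\tilde h$ and $c$ so that $\int e^{-c\circ g}dF=1$. For small $\eta$, the inequalities $\tilde h<0$, $\tilde h'>0$, $\tilde h''<0$, $\tilde S'\ne0$ and $|T(I)|>2$ all hold. Extend $\tilde h$ to a strictly concave log distribution function on $\R$, and apply Lemma \ref{lem:match}.\qed

\section{Proofs of Results in Section \ref{sec:est}}\label{app:est}

Throughout, $C$ and the constants in $O(\cdot)$ depend only on $\theta$, $M$ and, where relevant, $a$.

\subsection{Auxiliary Results}
The first result is the infinitesimal version of Lemma \ref{lem:four}. Its proof uses the classical link between zeros of the Schwarzian derivative and contact with M\"obius maps (see Ovsienko and Tabachnikov, 2005).

\begin{lemma}\label{lem:lin}
For $u\in[0,L-1]$, let $m_{ij}=m(u+\nu_i+\nu_j)$. For all $b,d\in\R^4$,
\[
\max_j\big(|b_j-b_0|+|d_j-d_0|\big)\le C\max_{i<j}|b_i-b_j+m_{ij}(d_i-d_j)|.
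\]
\end{lemma}

\begin{proof}
By homogeneity and compactness, it suffices to show that $d$, and hence $b$, is constant when the right side is zero. Write $d_{ij}=d_j-d_i$. Then $m_{ij}d_{ij}+m_{jk}d_{jk}=m_{ik}d_{ik}$ for $i<j<k$. Eliminating $d_{01}$ and $d_{23}$ gives, for $k=2,3$ and $i=0,1$,
\[
(m_{01}-m_{0k})d_{0k}=(m_{01}-m_{1k})d_{1k},\qquad (m_{i2}-m_{23})d_{i2}=(m_{i3}-m_{23})d_{i3}.
\]
All the coefficients are positive. If $d$ is not constant, then $d_{02},d_{03},d_{12},d_{13}$ are therefore all nonzero. Put $x_{ij}=u+\nu_i+\nu_j$ and $\rho(x)=(m_{01}-m(x))/(m(x)-m_{23})$. Computing $d_{02}d_{13}/(d_{03}d_{12})$ from each pair of equations yields
\begin{equation}\label{eq:invol}
\rho(x_{02})\rho(x_{13})=\rho(x_{03})\rho(x_{12})=:1/\kappa.
\end{equation}

The function $\rho$ increases from $0$ to $\infty$ on $[x_{01},x_{23})$. The reflection $\bar x=x_{01}+x_{23}-x$ exchanges $x_{02}$ with $x_{13}$, and $x_{03}$ with $x_{12}$. Define $\Lambda$ on $[0,\infty)$ by $\Lambda(\rho(x))=1/\rho(\bar x)$, so that $\Lambda(0)=0$ and $\Lambda'>0$. By M\"obius invariance and the chain rule, its Schwarzian derivative satisfies
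\[
S_\Lambda(\rho(x))\,\rho'(x)^2=S(\bar x)-S(x).
\]
As $S$ is strictly monotone, $S_\Lambda$ has exactly one positive zero.

By \eqref{eq:invol}, $\Lambda(r)-\kappa r$ vanishes at $0$ and at $\rho(x_{02}),\rho(x_{03}),\rho(x_{12}),\rho(x_{13})$. These points are distinct unless $x_{03}=x_{12}$. In that case the common root is double, because $\rho(x)\rho(\bar x)$ is symmetric about it. By Rolle's theorem, $\Lambda'=\kappa$ at four distinct positive points. Hence $((\Lambda')^{-1/2})''=-\tfrac12(\Lambda')^{-1/2}S_\Lambda$ has two positive zeros, a contradiction.
\end{proof}

\begin{lemma}\label{lem:poinc}
Let $b\in C[0,L]$ and $\epsilon=\max_j\|b(\cdot+\nu_j)-b\|_{L^2[0,L-1]}$. Let $A$ satisfy $\int_0^LA=0$, and let $\|A\|_{BV}$ be its supremum norm plus its total variation. Then $|\int_0^LAb|\le C\|A\|_{BV}\,\epsilon$.
\end{lemma}

\begin{proof}
Let $b^\circ$ be the $1$-periodic extension of $b|_{[0,1)}$, with Fourier coefficients $b_k$. Telescoping the increments by $\nu_3=1$ gives $\|b-b^\circ\|_{L^2[0,L]}\le C\epsilon$. Since $L>2$, it follows that $\|b^\circ(\cdot+\nu_j)-b^\circ\|_{L^2[0,1]}\le C\epsilon$ for $j=1,2$. By Parseval's identity, $\sum_k|b_k|^2R_k\le C\epsilon^2$, where $R_k=\langle k\nu_1\rangle^2+\langle k\nu_2\rangle^2$. Integration by parts gives $|\int_0^LA(s)e^{2\pi iks}ds|\le\|A\|_{BV}/|k|$ for $k\ne0$, and the integral is zero for $k=0$. By the Cauchy--Schwarz inequality,
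\[
\Big|\int_0^LAb^\circ\Big|\le\|A\|_{BV}\Big(\sum_{k\ne0}\frac1{k^2R_k}\Big)^{1/2}\Big(\sum_k|b_k|^2R_k\Big)^{1/2}.
\]
The first sum is finite by Assumption \ref{ass:est}(2). Adding the contribution of $b-b^\circ$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stable}}
Put $T=\tilde g\circ g^{-1}$ and $b=(\log\tilde f-\log f)\circ g^{-1}$. Both are bounded in $C^5[0,L]$, uniformly over $\Theta$. Write $\tilde p_z=p_z(\cdot\,;\tilde\theta)$. All densities are bounded away from zero, so $\log\tilde p_z-\log p_z=O(\delta)$.

\emph{Step 1: approximate matching.} For $\tilde u\in[0,\tilde g(1)-1]$, let $y_i=\tilde g^{-1}(\tilde u+\tilde\nu_i)$ and $t_i=g(y_i)$. The gaps $t_{i+1}-t_i$ are at least $M^{-3}$. The table $\tilde p_j(y_i)/\tilde f(y_i)$ is symmetric, so
\begin{equation}\label{eq:approx}
h(t_i+\nu_j)-h(t_j+\nu_i)-b(t_i)+b(t_j)=O(\delta).
\end{equation}
We claim that $d_i:=t_i-t_0-\nu_i$ is $O(\delta)$. If not, there is a sequence of pairs $(\tilde\theta,\tilde u)$ along which $\delta=o(|d|)$, with $d\neq0$. In particular $\delta\to0$. Pass to a subsequence along which $t_i$ and $b(t_i)$ converge. By Lemma \ref{lem:four}, the limit of $t_i$ is $u+\nu_i$ for some $u\in[0,L-1]$, so $d\to0$. The mean value theorem turns \eqref{eq:approx} into
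\[
m_{ij}(d_i-d_j)-b(t_i)+b(t_j)=o(|d|).
\]
Lemma \ref{lem:lin} then gives $|d|=o(|d|)$, which is absurd. So $d=O(\delta)$, and \eqref{eq:approx} gives $b(t_j)-b(t_0)=O(\delta)$.

As $\tilde u$ varies, $t_0$ moves continuously from $0$ to the value at which $t_3=L$. It therefore comes within $O(\delta)$ of every $u\in[0,L-1]$. Since $T$ and $b$ are Lipschitz, uniformly in such $u$,
\begin{equation}\label{eq:incr}
b(u+\nu_j)-b(u)=O(\delta),\qquad T(u+\nu_j)-T(u)=\tilde\nu_j+O(\delta).
\end{equation}
The case $j=3$ shows that $\gamma(s):=T(s)-s$ is within $O(\delta)$ of a $1$-periodic function. Integrating \eqref{eq:incr} over $u\in[0,1]$ then gives $\tilde\nu_j-\nu_j=O(\delta)$. So the increments of $\gamma$ by each $\nu_j$ are $O(\delta)$ too.

\emph{Step 2: the distribution function.} Let $A=[(1_{[0,y]}-F(y))f/g']\circ g^{-1}$. Then $\int A=0$, $\|A\|_{BV}\le C$, and $\tilde F(y)-F(y)=\int Ae^b$. Lemma \ref{lem:poinc}, applied to $e^b$, gives the first bound.

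\emph{Step 3: the structure.} We use the Landau--Kolmogorov inequality on a compact interval, $\|B^{(k)}\|_\infty\le C\|B\|_\infty^{1-k/r}\|B\|_{C^r}^{k/r}$. Let $\bar b$ be the average of $b$, and put $B(x)=\int_0^x(b-\bar b)$. Lemma \ref{lem:poinc} with $A=1_{[0,x]}-x/L$ gives $\|B\|_\infty=O(\delta)$. Since $B$ is bounded in $C^6$, $\|b-\bar b\|_{C^1}=O(\delta^{2/3})$. The function $b$ has a zero, because $f$ and $\tilde f$ are densities. Hence $\|b\|_{C^1}=O(\delta^{2/3})$. The same argument applies to $\gamma$, which vanishes at $0$. So $\tilde f-f$ and $\tilde g-g$ are $O(\delta^{2/3})$ in $C^1$.

By interpolation, $\log\tilde p_z-\log p_z$ is $O(\delta^{4/5})$ in $C^1$. Thus $\tilde h(\tilde g+\tilde\nu_z)-h(g+\nu_z)$ is $O(\delta^{2/3})$ in $C^1$. So is $\tilde h(\tilde g+\tilde\nu_z)-\tilde h(g+\nu_z)$, and therefore so is $(\tilde h-h)(g+\nu_z)$. The cases $z=0$ and $z=3$ cover $[0,L+1]$.\qed

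\subsection{Proof of Theorem \ref{thm:clt}}

\emph{Step 1: existence of weights.} Fix a direction $v$. Let $b=(\dot f/f)\circ g^{-1}$, $\gamma=\dot g\circ g^{-1}$ and $k_z=(\dot p_z(\theta,v)/p_z)\circ g^{-1}$. Then
\[
k_z(s)=b(s)+\dot h(s+\nu_z)+m(s+\nu_z)(\gamma(s)+\dot\nu_z).
\]
For $u\in[0,L-1]$, put $s_i=u+\nu_i$ and $d_i=\gamma(s_i)-\dot\nu_i$. The term $\dot h$ cancels in
\[
k_j(s_i)-k_i(s_j)=b(s_i)-b(s_j)+m_{ij}(d_i-d_j).
\]
By Lemma \ref{lem:lin}, $\|b(\cdot+\nu_j)-b\|_{L^2[0,L-1]}\le C\max_z\|k_z\|_{L^2}$. Also $\int a\dot f=\int Ab$, where $A=[(a-\Psi)f/g']\circ g^{-1}$ has bounded variation and zero integral. Lemma \ref{lem:poinc} gives
\[
\Big|\int a\dot f\Big|\le C\max_z\|\dot p_z(\theta,v)\|_{L^2}.
\]
By the Riesz representation theorem, the closed affine set
\[
\mathcal G=\Big\{\varphi\in L^2[0,1]^4:\ \int a\dot f=\sum_z\int\varphi_z\,\dot p_z(\theta,v)\text{ for all }v\Big\}
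\]
is nonempty. Since $\int p_z<1$, $\sigma(\cdot\,;\theta,\pi)$ is a Hilbert norm equivalent to the $L^2$ norm. Let $\varphi^*$ be the unique element of $\mathcal G$ that minimizes it.

\emph{Step 2: convergence of the weights.} The construction of $\hat\theta$ and Theorem \ref{thm:stable} give
\[
\|\hat\theta-\theta\|=O_P\big((\log n/n)^{10/33}\big)=o_P(n^{-3/10}).
\]
The derivatives of $h$ and $\hat h$ are uniformly Lipschitz. Taylor's theorem therefore gives
\begin{align}
\|\dot p_z(\hat\theta,v)-\dot p_z(\theta,v)\|_\infty&\le C\|\hat\theta-\theta\|\,\|v\|,\label{eq:t1}\\
\|p_z(\cdot\,;\theta)-p_z(\cdot\,;\hat\theta)-\dot p_z(\hat\theta,\theta-\hat\theta)\|_\infty&\le C\|\hat\theta-\theta\|^2.\label{eq:t2}
\end{align}
We claim that $\hat\varphi\to\varphi^*$ in $L^2$, in probability. By passing to subsequences, we may assume that $n^{3/10}\|\hat\theta-\theta\|\to0$ and $\hat\pi\to\pi$ almost surely, and argue along a sample path.

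The ratio $\sigma(\varphi;\hat\theta,\hat\pi)/\sigma(\varphi;\theta,\pi)$ tends to $1$ uniformly in $\varphi\neq0$. By \eqref{eq:t1}, $\varphi^*$ eventually satisfies \eqref{eq:balance}. Hence $\limsup\sigma(\hat\varphi;\theta,\pi)\le\sigma_*$. By \eqref{eq:balance} and \eqref{eq:t1}, every weak limit point of $\hat\varphi$ lies in $\mathcal G$. Its norm is at most $\sigma_*$, so it equals $\varphi^*$. Weak convergence and the bound on the norms give strong convergence. This also proves that the variance estimator is consistent.

\emph{Step 3: expansion.} Subtracting $\Psi$ from the result of step (3) of Algorithm \ref{alg} leaves
\[
\sum_z\Big\{\mathbb E_z[D\hat\varphi_z(Y)]-\int\hat\varphi_zp_z\Big\}+\Big[\sum_z\int\hat\varphi_z\{p_z-p_z(\cdot\,;\hat\theta)\}-\int a(f-\hat f)\Big].
\]
Apply \eqref{eq:t2}, and \eqref{eq:balance} with $v=\theta-\hat\theta$. The square bracket is
\[
O_P\big(n^{-3/10}\|\hat\theta-\theta\|+\|\hat\theta-\theta\|^2\big)=o_P(n^{-3/5}).
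\]
In the first sum, replacing $\hat\varphi$ by $\varphi^*$ costs $o_P(n^{-1/2})$. This follows from Step 2 and Chebyshev's inequality, conditionally on the first half and on the instrument values in the second. The frequencies of these values converge to $\pi_z$. Averaging over the two splits gives the stated expansion, and the central limit theorem gives the limit.

\emph{Step 4: efficiency.} For a direction $v$ with $C^5$ components, the path $\theta+tv$ stays in the model for small $|t|$, once $h+t\dot h$ is extended suitably outside $[0,L+1]$. These directions are dense among all directions. The score of the path is
\[
D\,\frac{\dot p_Z(Y)}{p_Z(Y)}-(1-D)\,\frac{\int\dot p_Z}{1-\int p_Z}.
\]
Since $\Psi$ does not depend on $\pi$, every mean-zero influence function has mean zero given $Z$. It can then be written as $\pi_Z^{-1}\{D\varphi_Z(Y)-\int\varphi_Zp_Z\}$ for a unique $\varphi\in L^2[0,1]^4$. This function has variance $\sigma^2(\varphi;\theta,\pi)$, and its covariance with the score is $\sum_z\int\varphi_z\dot p_z$. So influence functions correspond exactly to the elements of $\mathcal G$, and $\varphi^*$ gives the one of least variance. That variance is the efficiency bound (van der Vaart, 1998, Section 25.3).\qed

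\end{document}
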